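# Quadratic Lower Bounds for Deciding Proximity Problems via Polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many sign tests of polynomials are needed to decide whether two polygonal curves with $m$ and $k$ vertices are within a given distance. The model is the randomized algebraic decision tree of degree $\Delta$, whose tests may involve all input coordinates and arbitrary real coefficients. We prove an unconditional lower bound of $\Omega(km/\Delta^2)$ for the Fréchet, discrete Fréchet, weak Fréchet and Hausdorff distances in $\mathbb R^d$ when $d\ge 2\Delta+3$. For dynamic time warping with squared distances we prove $\Omega(km/\Delta^4)$ already in the plane. The method also applies to affine degeneracy testing of $n$ points in a fixed dimension $d$, for every constant degree. It gives a polynomially superlinear bound for $d\ge4$, the bound $\Omega(n^{2-2/\lfloor d/2\rfloor})$ for $d\ge 6$, and an exponent that tends to infinity with $d$. To our knowledge, no bound above $N\log N$, for input size $N$, was known in this model for any of these problems.

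**Keywords:** algebraic decision trees, Fréchet distance, Hausdorff distance, dynamic time warping, degeneracy testing

## 1 Introduction

An algebraic decision tree answers a geometric question by testing the signs of bounded-degree polynomials in the input coordinates. Since the work of Steele and Yao [23] and Ben-Or [4], it has been a standard model for geometric lower bounds. The general techniques for this model count components or faces. For a problem on $N$ real numbers that is described by polynomially many constant-degree polynomials, these counts are $2^{O(N\log N)}$. The techniques therefore stop at $\Omega(N\log N)$.

Brüning, Cheng, Driemel and Huang [8] showed that distance queries between polygonal curves are decided by the signs of polynomials of constant degree. They used the small number of sign patterns to bound VC-dimensions and to build data structures. Their decision trees for a single query make at least $km$ tests [8, Table 3], although the count of sign patterns leaves room for a near-linear number. For linear predicates such a gap can be closed: $k$-SUM, for example, has decision trees of near-linear depth [20]. It is natural to ask whether the same holds for polynomial predicates.

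In this paper we show that it does not. We give a lower-bound method that does not count sign patterns, and we use it to determine the optimal depth for several of the distance queries of [8]. The method also gives polynomial lower bounds for degeneracy testing, where such bounds were known only for restricted kinds of tests.

### 1.1 Preliminaries

#### 1.1.1 Curves and distance measures

We write $\mathbb X^d_m$ for the set of polygonal curves in $\mathbb R^d$ with $m$ vertices. Vertices may repeat, and all norms are Euclidean. Let $P\in\mathbb X^d_m$ and $Q\in\mathbb X^d_k$.

The *Hausdorff distance* $d_H(P,Q)$ is the least $r$ such that each curve, as a point set, lies within distance $r$ of the other.

The *weak Fréchet distance* $d_{wF}(P,Q)$ is the infimum of $\max_s\|P(f(s))-Q(g(s))\|$ over continuous maps $f,g:[0,1]\to[0,1]$ that fix $0$ and $1$. The *Fréchet distance* $d_F$ also requires $f$ and $g$ to be non-decreasing.

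A *warping path* is a sequence of vertex pairs that leads from the two first vertices to the two last vertices. Each step advances one or both curves by one vertex. The *discrete Fréchet distance* $d_{dF}$ minimizes the largest distance of a pair on the path. As in [8], the *dynamic time warping distance* $d_{DTW}$ minimizes the sum of the squared distances of the pairs.

We have $d_{wF}\le d_F\le d_{dF}$. A *distance query* has input $(P,Q,r)$ and asks whether the distance is at most $r$.

#### 1.1.2 Algebraic decision trees

An *algebraic decision tree of degree $\Delta$* on $\mathbb R^N$ is a finite ternary tree. Each inner node holds a *test*, which is a real polynomial of degree at most $\Delta$ in the $N$ input coordinates, and branches on its sign. Each leaf holds an answer. The tree may depend on $N$, and each test has unit cost however many terms it has.

A *randomized tree* is a probability distribution on finitely many such trees that answers each input correctly with probability at least $2/3$. Its depth is the largest depth of these trees. We say that a problem *needs depth $L$* if every randomized tree of degree $\Delta$ for it has depth at least $L$. Throughout, $\Delta\ge2$.

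#### 1.1.3 Degeneracy testing

*Affine degeneracy testing* asks whether some $d+1$ of $n$ given points in $\mathbb R^d$ lie on a hyperplane. *Linear degeneracy testing* asks whether some $d$ of $n$ given vectors in $\mathbb R^d$ are linearly dependent.

### 1.2 Previous work

**Distances between curves.** Alt and Godau [2] decide the Fréchet and weak Fréchet distances with $O(km)$ tests of constant degree. The best unconditional lower bound we know of is $\Omega(n\log n)$ for $k=m=n$ [9]. In the plane there are algebraic decision trees of depth $O(n^{2-\alpha})$ for some $\alpha>0$ [10]. Near-quadratic lower bounds on running time are known under the Strong Exponential Time Hypothesis [6, 7]; see [5] for recent work in this line. They do not apply to decision trees, because their hard instances have few input bits and a tree can read them all.

**Restricted tests.** Affine degeneracy can be tested in $O(n^d)$ time [12]. Erickson and Seidel [15] proved a matching bound for trees that only make sidedness queries. Erickson [13] proved an $\Omega(n^{4/3})$ bound for point–line incidence detection by partitioning algorithms. There are also strong bounds for linear tests with few variables [1, 14]. Such bounds can fail when slightly richer tests are allowed, as Grønlund and Pettie showed for 3SUM [19].

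**Unrestricted tests.** Point location among hyperplanes needs a number of linear tests that is polynomial in the dimension and in the logarithm of the number of hyperplanes [21]. For $k$-SUM, $O(n\log^2n)$ tests suffice for every fixed $k$ [20]. For nonlinear predicates only smaller savings are known [3, 11]. If the degree is unbounded, the information-theoretic bound can be attained [17].

**Ideas used here.** Our adversary keeps many predicates close to zero and collapses one of them, as in [14, 15]. Leading terms with respect to independent infinitesimals were used for algebraic decision trees in [18]. Our hiding arguments resemble the simulation proofs for private simultaneous messages [16]. The curves in Section 6.2 adapt the OR-gadget of Bringmann [6].

## 2 Our results

Table 1 lists the bounds. All of them are unconditional and hold for randomized trees.

| Problem | Dimension | Depth needed at degree $\Delta$ | Reference |
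|---|---|---|---|
| Orthogonal pair | $d\ge2\Delta+1$ | $\Omega(km/\Delta^2)$ | Theorem 8 |
| Bichromatic closest pair, diameter | $d\ge2\Delta+2$ | $\Omega(km/\Delta^2)$ | Theorem 8 |
| $d_F,\ d_{dF},\ d_{wF},\ d_H$ | $d\ge2\Delta+3$ | $\Omega(km/\Delta^2)$ | Theorems 9, 10 |
| $d_{DTW}$ | $d\ge2$ | $\Omega(km/\Delta^4)$ | Theorem 11 |
| Degeneracy | $d\ge4$ | $\Omega(n^{1+1/(2\Delta+1)})$ | Corollary 13 |
| Degeneracy | $d\ge6$ | $\Omega(n^{2-2/\lfloor d/2\rfloor})$ | Corollary 13 |
| Degeneracy | $d\ge\ell^\ell$, $\ell\ge2$ | $\Omega(n^{\ell/2})$ | Corollary 13 |

*Table 1. The constants in the first four rows are absolute. In the last three rows, $d$ and $\Delta\ge d$ are constants.*

**Distance queries.** The dynamic programs for $d_{dF}$ and $d_{DTW}$ make $O(km)$ tests of degree two. So for every constant $\Delta$, the optimal depth is $\Theta(km)$ for $d_{DTW}$ in the plane and for $d_{dF}$ in dimension $d\ge2\Delta+3$. By [2], the same holds for $d_F$ and $d_{wF}$ once $\Delta$ exceeds an absolute constant. In particular, if $d$ tends to infinity arbitrarily slowly, no tree of constant degree decides the Fréchet distance in subquadratic depth. The quadratic bound cannot hold for all pairs $(d,\Delta)$, in view of [10].

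**Degeneracy testing.** Here the dimension is fixed and the degree is an arbitrary constant. The exponent is $\Omega(\log d/\log\log d)$. This separates degeneracy testing from $k$-SUM, whose exponent does not depend on $k$.

**Point location.** The data structures of [8] linearize the polynomials, which turns $N$ variables into $\Theta(N^2)$ variables in the case of quadrics. Theorem 8 gives $O(N^2)$ quadrics in $N$ variables for which point location needs $\Omega(N^2)$ tests of any fixed degree. So the quadratic cost cannot be avoided in general.

**Method.** The proofs have two steps. First, we give each input object its own tiny scale. The sign of a degree-$\Delta$ test then depends on at most $\Delta$ objects. Second, we construct a highly degenerate family of configurations with hidden free parameters. It admits two or more deformations that together change one predicate. If any one of the deformations is absent, the others look on any $\Delta$ objects like a small change of the hidden parameters. A test therefore notices the change only if it involves objects from all the deformations.

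## 3 Background results

We use a standard counting argument, a theorem of Rado, and a standard random construction.

**Lemma 1.** *Consider a randomized tree, an input $x$, and inputs $x^e$, $e\in\mathcal E$, whose correct answers differ from that of $x$. Suppose that every test has different signs at $x$ and $x^e$ for at most $B$ indices $e$. Then the depth is at least $|\mathcal E|/(3B)$.*

*Proof.* Let $L$ be the depth. In each tree of the distribution, $x^e$ leaves the path of $x$ for at most $LB$ indices $e$. For each $e$, the answers on $x$ and $x^e$ differ with probability at least $1/3$. Hence $|\mathcal E|/3\le LB$. ∎

**Theorem 2 (Rado [22]).** *Let $L_1,\dots,L_j$ be subspaces of a finite-dimensional vector space. There are linearly independent vectors $c_i\in L_i$ if and only if $\dim\sum_{i\in J}L_i\ge|J|$ for every $J\subseteq\{1,\dots,j\}$.*

For a hypergraph $(V,E)$, let $\mathcal C$ be the linear space of real $E\times V$ matrices whose rows sum to zero and in which row $e$ vanishes outside the edge $e$.

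**Lemma 3.** *Fix $\Delta\ge h\ge2$ and let $\gamma=(h-1)(1+1/\Delta)$. For all large $\nu$ there is an $h$-uniform hypergraph $(V,E)$ with $\nu$ vertices and $\Theta(\nu^\gamma)$ edges with the following property. For all $c\in\mathcal C$ outside a proper algebraic subset, any $\Delta$ or fewer rows of $c$ are linearly independent, and $c(e,u)\ne0$ whenever $u\in e$.*

*Proof.* Choose each $h$-set independently with probability $p=\nu^{-1+(h-1)/\Delta}$. The expected number of edges is $\Theta(\nu^\gamma)$. For $j\le\Delta$, the expected number of sets of $j$ edges that cover at most $j$ vertices is
$$O(\nu^jp^j)=O(\nu^{h-1})=o(\nu^\gamma).$$
Delete one edge from each such set. For some outcome at least $\Omega(\nu^\gamma)$ edges remain, and we keep $\Theta(\nu^\gamma)$ of them. Now any $j$ edges, $1\le j\le\Delta$, cover at least $j+1$ vertices.

Let $L_e$ be the space of zero-sum vectors supported on $e$, and let $J$ be a set of at most $\Delta$ edges. The dimension of $\sum_{e\in J}L_e$ is the number of vertices covered by $J$ minus the number of connected components of $J$. Applying the covering property to each component shows that this is at least $|J|$.

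By Theorem 2, the rows of any given set of at most $\Delta$ edges are independent for some $c\in\mathcal C$. So one of their maximal minors is a nonzero polynomial on $\mathcal C$. Each entry $c(e,u)$ with $u\in e$ is also a nonzero polynomial on $\mathcal C$. The lemma holds outside the zero sets of these finitely many polynomials. ∎

## 4 Reducing arbitrary tests to local tests

A *configuration* is a tuple $z=(z_1,\dots,z_n)$ of *objects* $z_i\in\mathbb R^D$. The *support* of a polynomial in $z$ is the set of objects on which it depends. The polynomial is *local* if its support has size at most $\Delta$. Its degree is unrestricted.

**Definition 1.** A map $F:\mathbb R^n\times(\mathbb R^D)^n\to\mathbb R^N$ is *separable* if
$$F(\lambda,z)=x_0+\sum_{i=1}^nF_i(\lambda_i,z_i),$$
where $x_0$ is constant and each $F_i$ is a polynomial map with $F_i(0,z_i)=0$.

Fix numbers $\tau_1,\dots,\tau_n\in[1,2)$ that are linearly independent over $\mathbb Q$. For $t>0$ we set $\lambda_i=t^{\tau_i}$ and write $F_t(z)=F(\lambda,z)$.

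**Lemma 4.** *Let $F$ be separable, and let $T$ be a polynomial on $\mathbb R^N$ of degree at most $\Delta$ such that $T\circ F$ is not identically zero. There is a nonzero local polynomial $T^*$ such that, whenever $T^*(z)\ne0$,*
$$\operatorname{sgn}T(F_t(z))=\operatorname{sgn}T^*(z)\qquad\text{for all sufficiently small }t>0.$$

*Proof.* Write $T(F(\lambda,z))=\sum_{I\in\mathbb N^n}\lambda^IT_I(z)$. The left side is a linear combination of products of at most $\Delta$ factors. Each factor is a positive power of some $\lambda_i$ times a polynomial in $z_i$. Hence $T_I$ depends only on the objects $z_i$ with $I_i>0$, and it is zero if there are more than $\Delta$ such objects.

After the substitution, $\lambda^I=t^{\langle\tau,I\rangle}$, and these exponents are distinct for distinct $I$. Let $T^*$ be the nonzero $T_I$ with the smallest exponent. Its term dominates as $t\to0$. ∎

In our constructions we fix a finite set $\mathcal E$ of *events* and a rule that says which events a set of objects *covers*.

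**Corollary 5.** *Let $F$ be a separable map into the inputs of a decision problem. Suppose that any set of at most $\Delta$ objects covers at most $B$ events. Suppose also that for every finite set $\mathcal T$ of nonzero local polynomials there are configurations $z$ and $z^e$, $e\in\mathcal E$, such that:*

1. *every $T\in\mathcal T$ is nonzero at $z$, and has the same sign at $z^e$ unless its support covers $e$;*
2. *for every $e$ and all sufficiently small $t$, the inputs $F_t(z)$ and $F_t(z^e)$ have different answers.*

*Then the problem needs depth $|\mathcal E|/(3B)$.*

*Proof.* Take a randomized tree. Tests $T$ with $T\circ F\equiv0$ vanish on all the inputs under consideration. Let $\mathcal T$ consist of the polynomials $T^*$ for the remaining tests. There are finitely many tests and events, so a single small $t$ works for all of them in Lemma 4 and in condition 2. Apply Lemma 1 to $x=F_t(z)$ and $x^e=F_t(z^e)$. ∎

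The next lemma finds a point near a degenerate family at which no test notices a small change of the parameters of the family.

**Lemma 6.** *Let $\Phi$ be a rational map from a Euclidean space to $(\mathbb R^D)^n$ that is defined on an open set $Y$. Let $W\subseteq Y\times(\mathbb R^D)^n$ be open and nonempty, and let $\mathcal T$ be a finite set of nonzero polynomials. There are $(y_0,w)\in W$ and $\delta>0$ such that every $T\in\mathcal T$ has a constant nonzero sign on*
$$\{\Phi(y)+\eta w:\ \|y-y_0\|<\delta,\ 0<\eta<\delta\}.$$

*Proof.* The function $T(\Phi(y)+\eta w)$ is a polynomial in $\eta$ whose coefficients are rational in $(y,w)$. It is not identically zero, because $w$ is arbitrary. Write it as
$$\eta^j\bigl(C_T(y,w)+\eta R_T(y,w,\eta)\bigr)\qquad\text{with }C_T\not\equiv0.$$
Choose $(y_0,w)\in W$ at which none of the $C_T$ vanishes. By continuity, the sign is that of $C_T(y_0,w)$ when $y$ is near $y_0$ and $\eta>0$ is small. ∎

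## 5 Hiding one inner product

In this section $D=2\Delta+1$, and the objects are vectors $a_1,\dots,a_M,b_1,\dots,b_K\in\mathbb R^D$. The events are the $MK$ pairs $(i,j)$. A set covers $(i,j)$ if it contains both $a_i$ and $b_j$. So $\Delta$ objects cover at most $\Delta^2/4$ events.

**Lemma 7.** *Let $\mathcal T$ be a finite set of nonzero local polynomials. There is a configuration $z$ in which all products $\langle a_i,b_j\rangle$ are positive, and for each $(i,j)$ there are configurations $z_0^{ij}$ and $z_-^{ij}$ in which $\langle a_i,b_j\rangle$ is zero and negative, respectively. Every $T\in\mathcal T$ is nonzero at $z$, and has the same sign at $z^{ij}_0$ and $z^{ij}_-$ unless its support covers $(i,j)$.*

*Proof.* **The family.** Write $\mathbb R^D=\mathbb R^\Delta\times\mathbb R^\Delta\times\mathbb R$, and let $\omega=(0,0,1)$. With $v(i)=(1,i,\dots,i^{\Delta-1})$, put
$$A_i=(v(i),0,0),\qquad B_j=(0,v(j),0).$$
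Any $\Delta$ of the $A_i$ are linearly independent, and so are any $\Delta$ of the $B_j$. For an invertible matrix $G$, let $\Phi(G)$ be the configuration
$$a_i=GA_i,\qquad b_j=G^{-\top}B_j.$$
All products $\langle a_i,b_j\rangle$ vanish in $\Phi(G)$.

Let $W$ be the set of pairs $(G,w)$, where $w=(a'_1,\dots,a'_M,b'_1,\dots,b'_K)$, for which all the numbers
$$c_{ij}=\langle a'_i,G^{-\top}B_j\rangle+\langle GA_i,b'_j\rangle$$
are positive. This set is open. It is nonempty, since we may take $G=I$, $a'_i=(0,v(0),0)$ and $b'_j=0$.

Lemma 6 provides $(G_0,w)\in W$ and $\delta>0$. Put $z=\Phi(G_0)+\eta w$. In $z$ we have $\langle a_i,b_j\rangle=\eta c_{ij}+O(\eta^2)$, which is positive for small $\eta$.

**The deformation.** Fix $(i,j)$ and $\theta\in[0,2c_{ij}]$. Obtain $z(\theta)$ from $z$ by adding $\sqrt\eta\,G_0\omega$ to $a_i$ and subtracting $\theta\sqrt\eta\,G_0^{-\top}\omega$ from $b_j$. Since $\omega$ is orthogonal to $A_i$ and $B_j$, in $z(\theta)$ we have
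$$\langle a_i,b_j\rangle=\eta(c_{ij}-\theta)+O(\eta^{3/2}).$$
For small $\eta$, this is positive at $\theta=0$ and negative at $\theta=2c_{ij}$. Let $z_-^{ij}=z(2c_{ij})$, and let $z_0^{ij}=z(\theta)$ for an intermediate $\theta$ at which the product vanishes.

**The deformation is locally invisible.** Let $S$ be a set of at most $\Delta$ objects that does not cover $(i,j)$. We find a matrix $H=I+O(\sqrt\eta)$ such that $z(\theta)$ agrees with $\Phi(G_0H)+\eta w$ on $S$.

Suppose that $b_j\notin S$. By linear independence, there is $\varphi\in\mathbb R^\Delta\times\{0\}\times\{0\}$ such that, for each $a_{i'}\in S$, the product $\langle\varphi,A_{i'}\rangle$ is $1$ if $i'=i$ and $0$ otherwise. Take
$$H=I+\sqrt\eta\,\omega\varphi^\top,\qquad\text{so that}\qquad H^{-\top}=I-\sqrt\eta\,\varphi\omega^\top.$$
Among the $A_{i'}$ with $a_{i'}\in S$, the matrix $H$ adds $\sqrt\eta\,\omega$ to $A_i$ and fixes the others. The matrix $H^{-\top}$ fixes every $B_{j'}$. This is the required agreement.

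Otherwise $a_i\notin S$. Choose $\psi\in\{0\}\times\mathbb R^\Delta\times\{0\}$ such that, for each $b_{j'}\in S$, the product $\langle\psi,B_{j'}\rangle$ is $1$ if $j'=j$ and $0$ otherwise. Take
$$H=I+\theta\sqrt\eta\,\psi\omega^\top,\qquad\text{so that}\qquad H^{-\top}=I-\theta\sqrt\eta\,\omega\psi^\top.$$
Then $H$ fixes every $A_{i'}$. Among the $B_{j'}$ with $b_{j'}\in S$, the matrix $H^{-\top}$ subtracts $\theta\sqrt\eta\,\omega$ from $B_j$ and fixes the others.

There are finitely many choices of $(i,j)$ and $S$, and $\theta$ is bounded. So for small $\eta<\delta$ we have $\|G_0H-G_0\|<\delta$ in all cases. By Lemma 6, every $T\in\mathcal T$ with support $S$ has the same nonzero sign at $z$ and $z(\theta)$. ∎

## 6 Lower bounds for distance queries

We apply Corollary 5 with the configurations of Lemma 7. Each application gives depth $4MK/(3\Delta^2)$, and it remains to define $F$ and check condition 2.

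Let $\lambda_i$ be the scale of $a_i$ and $\mu_j$ the scale of $b_j$. Since all $\tau_i$ lie in $[1,2)$, every scale is at most $t$ when $t<1$, and
$$t^4=o(\lambda_i\mu_j)\qquad\text{as }t\to0. \tag{1}$$
All statements below are for fixed configurations and sufficiently small $t$. We reach higher dimensions by appending zero coordinates, and larger curve sizes by repeating the last vertex.

### 6.1 Point sets

For a sign $\varepsilon\in\{+1,-1\}$, define points of $\mathbb R^{D+1}$ by
$$p_i=\Bigl(\lambda_ia_i,\ \tfrac12\lambda_i^2\|a_i\|^2\Bigr),\qquad q_j=\Bigl(-\varepsilon\mu_jb_j,\ 1-\tfrac12\mu_j^2\|b_j\|^2\Bigr).$$
Any input made of these points and constants is a separable function of the configuration. Expanding the square gives
$$\|p_i-q_j\|^2=1+2\varepsilon\lambda_i\mu_j\langle a_i,b_j\rangle+\tfrac14\bigl(\lambda_i^2\|a_i\|^2+\mu_j^2\|b_j\|^2\bigr)^2.$$
The last term is $O(t^4)$. By (1), whenever $\langle a_i,b_j\rangle\ne0$,
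$$\operatorname{sgn}(\|p_i-q_j\|-1)=\varepsilon\operatorname{sgn}\langle a_i,b_j\rangle. \tag{2}$$

**Theorem 8.** *Given a set of $m$ points and a set of $k$ points in $\mathbb R^d$, each of the following questions needs depth $4km/(3\Delta^2)$.*

1. *For $d\ge2\Delta+1$: is a vector of the first set orthogonal to a vector of the second?*
2. *For $d\ge2\Delta+2$: is a point of the first set within distance $1$ of a point of the second?*
3. *For $d\ge2\Delta+2$: is the diameter of the union at most $1$?*

*Proof.* Let $M=m$ and $K=k$. For the first question, use the vectors $\lambda_ia_i$ and $\mu_jb_j$ with the configurations $z$ and $z_0^{ij}$. For the other two, use the points $p_i$ and $q_j$ with $z$ and $z_-^{ij}$, taking $\varepsilon=+1$ and $\varepsilon=-1$, respectively. The answers differ by (2). In the third case we also use that distances within each set tend to zero. ∎

For the next two subsections, let $u$ be the last unit vector of $\mathbb R^{D+1}$, and let $u^*=\frac54u$. As $t\to0$ we have $p_i\to0$ and $q_j\to u$, so $\langle q_j-p_i,u^*-q_j\rangle\to\frac14$. Hence
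$$q_j\text{ is the point of the segment }\overline{q_ju^*}\text{ closest to }p_i. \tag{3}$$
We write points of $\mathbb R^{D+2}=\mathbb R^{2\Delta+3}$ as $[x,s]$, where $x\in\mathbb R^{D+1}$, and call $s$ the *height*.

### 6.2 Fréchet distances

**Theorem 9.** *Let $d\ge2\Delta+3$ and $k,m\ge7$. Distance queries on $\mathbb X^d_m\times\mathbb X^d_k$ under each of $d_F$, $d_{dF}$ and $d_{wF}$ need depth $\Omega(km/\Delta^2)$.*

*Proof.* Take $\varepsilon=+1$ and $r=1$. Place $p_i$, $q_j$ and $u^*$ at height $0$, and define
$$s^\pm=[u,\pm\tfrac12],\qquad g^\pm=[u^*,\pm\tfrac54],\qquad o=[\tfrac12u,0].$$
The curves are
$$P=(s^-,\ p_1,s^+,p_1,s^-,\ p_2,s^+,p_2,s^-,\ \dots,\ p_M,s^+,p_M,s^-),$$
$$Q=(o,\ g^-,\ u^*,q_1,u^*,q_2,\dots,u^*,q_K,u^*,\ g^+,\ o).$$
They have $4M+1$ and $2K+5$ vertices, so we can take $M=\Theta(m)$ and $K=\Theta(k)$.

*In $z$ we have $d_{wF}(P,Q)>1$.* Let $Q'$ be the part of $Q$ from $g^-$ to $g^+$, and let $\rho$ be the least distance between a point $p_i$ and $Q'$. The distance from $p_i$ to the segment $\overline{g^-g^+}$ tends to $\frac54$. Together with (2) and (3), this gives $\rho>1$.

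Any pair of continuous traversals has a time interval during which the point on $Q$ stays in $Q'$ and moves from $g^-$ to $g^+$. If the point on $P$ has non-negative height at the start of this interval, or non-positive height at its end, then the distance at that moment is at least $\frac54$. Otherwise the point on $P$ passes through height $0$. It is then at some $p_i$, and the distance is at least $\rho$. Hence $d_{wF}(P,Q)\ge\min\{\frac54,\rho\}>1$.

*In $z_-^{ij}$ we have $d_{dF}(P,Q)\le1$.* Every vertex of $P$ is within distance $1$ of $o$. Both $s^-$ and $s^+$ are within distance $1$ of $u^*$ and of all $q_{j'}$. Also $\|s^--g^-\|=\|s^+-g^+\|<1$, and $\|p_i-q_j\|<1$ by (2). So the following warping path has cost at most $1$.

1. With $Q$ at its first vertex, advance $P$ to the copy of $s^-$ just before the first copy of $p_i$.
2. Advance $Q$ to $q_j$.
3. Advance $P$ through $p_i$ to $s^+$.
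4. Advance $Q$ to its last vertex.
5. Advance $P$ to its last vertex.

Since $d_{wF}\le d_F\le d_{dF}$, the answers differ for all three distances. ∎

### 6.3 Hausdorff distance

**Theorem 10.** *Let $d\ge2\Delta+3$ and $k,m\ge7$. Distance queries on $\mathbb X^d_m\times\mathbb X^d_k$ under $d_H$ need depth $\Omega(km/\Delta^2)$.*

*Proof.* Take $\varepsilon=-1$ and $r=\sqrt5/2$. Note that $1<r<\frac54$.

The curve $Q$ is a comb. For $s=1,\dots,2K$, it visits
$$[u^*,s],\quad[q_{\lceil s/2\rceil},s],\quad[u^*,s].$$
It consists of a *spine* from $[u^*,1]$ to $[u^*,2K]$ and one *tooth* at each integer height.

The curve $P$ visits $[p_i,1],[p_i,2K],[p_i,1]$ for $i=1,\dots,M$, and then runs along the spine from $[u^*,1]$ to $[u^*,2K]$. The curves $P$ and $Q$ have $3M+2$ and $6K$ vertices.

*In $z$ we have $d_H(P,Q)\le r$.* Every point of $Q$ is within $\frac14+o(1)$ of the spine, which is an edge of $P$. For the other direction, (2) gives $\|p_i-q_j\|<1$ for all $i,j$. A point $[p_i,s]$ of $P$ differs in height by at most $\frac12$ from the tip of some tooth, so its squared distance to $Q$ is less than $\frac54$. An edge of $P$ at height $1$ has both endpoints within distance $1$ of $[q_1,1]$. The remaining edge of $P$ lies on $Q$.

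*In $z_-^{ij}$ we have $d_H(P,Q)>r$.* Consider the point $[p_i,2j-\frac12]$ of $P$. Its distance to the spine tends to $\frac54$. By (2) and (3), its squared distance to each of the teeth at heights $2j-1$ and $2j$ is $\|p_i-q_j\|^2+\frac14>\frac54$. Every other tooth differs from it in height by at least $\frac32$. ∎

### 6.4 Dynamic time warping

A sum along a warping path can evaluate a long inner product. So here the dimension does not have to grow with the degree.

**Theorem 11.** *Let $d\ge2$ and $k,m\ge2\Delta+4$. Distance queries on $\mathbb X^d_m\times\mathbb X^d_k$ under $d_{DTW}$ need depth $\Omega(km/\Delta^4)$.*

*Proof.* We encode $a_i$ and $b_j$ by *blocks* $X_i=(x_{i,0},\dots,x_{i,D})$ and $Y_j=(y_{j,0},\dots,y_{j,D})$ of points in the plane. The *heads* of the blocks are
$$x_{i,0}=\Bigl(1,\ -\lambda_i\sum_{c=1}^Da_{i,c}\Bigr),\qquad y_{j,0}=(0,-1).$$
For $1\le c\le D$, the other points are
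$$x_{i,c}=(\lambda_ia_{i,c},\ 1),\qquad y_{j,c}=(-1-\mu_jb_{j,c},\ 0).$$
The terms that are linear in $\lambda_i$ cancel in the sum
$$\sum_{c=0}^D\langle x_{i,c},y_{j,c}\rangle=-\lambda_i\mu_j\langle a_i,b_j\rangle. \tag{4}$$
With $0$ denoting the origin, let
$$P=(0,X_1,0,X_2,\dots,0,X_M,0),\qquad Q=(0,Y_1,0,Y_2,\dots,0,Y_K,0).$$
We can take $M=\Theta(m/\Delta)$ and $K=\Theta(k/\Delta)$. Let $R$ be the sum of the squared norms of all vertices of both curves, and let $r=R-\lambda_1^4$. The input $(P,Q,r)$ is a separable function of the configuration.

Call a warping path *tight* if it uses every block vertex exactly once and never pairs a head with a block vertex that is not a head.

A pair $(p,q)$ costs $\|p\|^2+\|q\|^2-2\langle p,q\rangle$. At $t=0$, all block vertices are unit vectors. The inner product of a block vertex of $P$ and a block vertex of $Q$ is then $-1$ if exactly one of them is a head, and $0$ otherwise. So a path that is not tight costs at least $R+1$ at $t=0$. By continuity, it costs more than $R$ for small $t$.

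Suppose that a tight path pairs $x_{i,c}$ with $y_{j,c'}$. Both vertices are used only once, so the steps before and after this pair advance both curves. Going back $\min\{c,c'\}$ steps in this way, we reach a pair of block vertices that contains a head. Both must be heads, so $c=c'$. Going forward as well, we see that the path matches $X_i$ and $Y_j$ entirely, vertex by vertex. By (4), a tight path therefore costs
$$R+2\sum\lambda_i\mu_j\langle a_i,b_j\rangle,$$
where the sum is over the pairs of blocks that it matches.

In $z$, every path thus costs at least $R>r$. In $z_-^{ij}$, use the following path.

1. With $Q$ at its first vertex, advance $P$ to the origin just before $X_i$.
2. Advance $Q$ to the origin just before $Y_j$.
3. Advance both curves together through these blocks to the next origins.
4. Finish $Q$, and then finish $P$.

This path is tight and matches only $X_i$ with $Y_j$. It costs $R+2\lambda_i\mu_j\langle a_i,b_j\rangle$, which is less than $r$ by (1). ∎

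## 7 Degeneracy testing in fixed dimension

Lemma 7 needs a high dimension because any $\Delta$ of its vectors $A_i$ must be independent. We now let the rows of the sparse matrices of Lemma 3 play this role. Each predicate then involves a number of objects that does not depend on $\Delta$.

**Theorem 12.** *Let $\ell,h\ge2$, $d\ge\ell h^{\ell-1}$ and $\Delta\ge d$ be constants, and let $\gamma=(h-1)(1+1/\Delta)$. Linear and affine degeneracy testing of $n$ vectors or points in $\mathbb R^d$ need depth*
$$\Omega\bigl(n^{\ell\gamma/(\gamma+\ell-1)}\bigr).$$

We prove the theorem in the next three subsections. Take the hypergraph $(V,E)$ of Lemma 3, with $\nu=\Theta(n^{1/(\gamma+\ell-1)})$ chosen so that $\ell|E|\nu^{\ell-1}+d+1\le n$.

### 7.1 The degenerate family

For $v\in V^\ell$, let $v_{-j}$ denote $v$ without its $j$-th entry. The objects are vectors in $\mathbb R^d$. There is one *structured* object for each triple $(j,e,v_{-j})$ with $1\le j\le\ell$, $e\in E$ and $v_{-j}\in V^{\ell-1}$. We call $j$ its *class*. We add *free* objects until there are $n$ objects in the linear problem and $n-1$ in the affine problem.

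A parameter vector $y$ consists of the following data, and ranges over a linear space:

- matrices $c^1,\dots,c^\ell\in\mathcal C$;
- functions $A^1,\dots,A^{\ell-1}:V^\ell\to\mathbb R^d$;
- a scalar $\sigma$ for each structured object;
- a vector for each free object.

Write $A^\ell=A^1+\dots+A^{\ell-1}$. In the configuration $\Phi(y)$, each free object equals its parameter, and the structured objects are
$$Z(j,e,v_{-j})=\sigma(j,e,v_{-j})\sum_{v_j\in e}c^j(e,v_j)\,A^j(v). \tag{5}$$

The events are the tuples $\mathbf e=(e_1,\dots,e_\ell)\in E^\ell$. A set of objects covers $\mathbf e$ if, for every $j$, it contains an object of the form $(j,e_j,\cdot)$. So $\Delta$ objects cover at most $(\Delta/\ell)^\ell$ events.

The *group* of $\mathbf e$ consists of $d$ objects. These are the $d_0=\ell h^{\ell-1}$ objects $(j,e_j,v_{-j})$ with $v_i\in e_i$ for all $i\ne j$, and the first $d-d_0$ free objects. Give the structured objects of the group the weights
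$$\rho(j,e_j,v_{-j})=\pm\frac{\prod_{i\ne j}c^i(e_i,v_i)}{\sigma(j,e_j,v_{-j})},$$
with the plus sign for $j=\ell$ and the minus sign otherwise. The free objects get weight zero. By (5),
$$\sum_{\text{group}}\rho Z=\sum_{v\in e_1\times\dots\times e_\ell}\ \prod_{i=1}^\ell c^i(e_i,v_i)\,\Bigl(A^\ell(v)-\sum_{j<\ell}A^j(v)\Bigr)=0. \tag{6}$$
This identity does not use that the rows of the $c^i$ sum to zero.

Call $y$ *generic* if all scalars $\sigma$ are nonzero, every $c^j$ has the properties in Lemma 3, and every group has rank $d-1$.

We check that generic parameters exist. Fix nonzero scalars and such matrices. Regard the $d_0$ structured objects of a group, divided by their scalars, as linear forms in the values $A^j(v)$, $j<\ell$. A relation among these forms with coefficients $f_j(v_{-j})$ must satisfy
$$f_j(v_{-j})\,c^j(e_j,v_j)+f_\ell(v_{-\ell})\,c^\ell(e_\ell,v_\ell)=0$$
for all $j<\ell$ and all $v\in e_1\times\dots\times e_\ell$. So $f_\ell(v_{-\ell})/c^j(e_j,v_j)$ does not depend on $v_j$, for each $j<\ell$. Hence $f_\ell$ is a multiple of $\prod_{j<\ell}c^j(e_j,v_j)$, and it determines the other $f_j$.

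The forms therefore span a space of dimension $d_0-1$. It follows that the group has rank $d-1$ for almost all choices of the $A^j$ and of the free vectors. So the generic parameters form a nonempty open set.

Let $\mathcal T$ be a finite set of nonzero local polynomials. Lemma 6 provides a generic $y_0$, a direction $w$ and $\delta>0$. Put $z=\Phi(y_0)+\eta w$ for a small $\eta>0$.

### 7.2 The deformation

Fix an event $\mathbf e$. Let $Z_1,\dots,Z_d$ be its group in $\Phi(y_0)$, ordered so that $Z_1$ is structured. The only linear relation among them is (6), and its weight $\rho_1$ is nonzero. Hence $Z_2,\dots,Z_d$ are independent. Choose a vector $\omega$ outside their span.

For real numbers $\alpha$ and $\beta$, define a configuration $\Psi(\alpha,\beta)$ from $y_0$ in two steps.

1. For each $j<\ell$, add $\alpha$ to one fixed entry $c^j(e_j,u_j)$ with $u_j\in e_j$. Then compute the objects by (5).
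2. Add $\beta\,\sigma(\ell,e_\ell,v_{-\ell})\,\omega$ to the object $(\ell,e_\ell,v_{-\ell})$, for every $v_{-\ell}\in V^{\ell-1}$.

Compute the weights $\rho$ from the modified matrices. Identity (6) still holds after the first step. The row $e_j$ of $c^j$ now sums to $\alpha$ for each $j<\ell$. So after the second step, the weighted sum of the group is $\alpha^{\ell-1}\beta\,\omega$.

Put
$$z(\theta)=\Psi(\eta^{1/\ell},\theta\eta^{1/\ell})+\eta w.$$
The weighted sum of the group in $z(\theta)$ is $\eta\,(\theta\omega+\sum\rho w)$. Use it to replace the first column of the determinant of the group. Uniformly for bounded $\theta$, this gives
$$\frac1\eta\det\bigl(\text{group of }\mathbf e\text{ in }z(\theta)\bigr)\ \longrightarrow\ \frac1{\rho_1}\det\Bigl(\theta\omega+\sum\rho w,\ Z_2,\dots,Z_d\Bigr)$$
as $\eta\to0$, where the weights on the right are those of $y_0$.

By the choice of $\omega$, the limit is a non-constant affine function of $\theta$. Fix $\theta_0$ such that it has opposite signs at $-\theta_0$ and $\theta_0$. For small $\eta$, the determinant then vanishes at some $\theta\in[-\theta_0,\theta_0]$. Let $z^{\mathbf e}$ be this configuration $z(\theta)$. In $z^{\mathbf e}$, the group of $\mathbf e$ is linearly dependent.

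### 7.3 The deformation is locally invisible

**Claim.** *Let $S$ be a set of at most $\Delta$ objects that does not cover $\mathbf e$. For small $\alpha$ and $\beta$, there is a parameter vector $y=y_0+O(|\alpha|+|\beta|)$ such that $\Psi(\alpha,\beta)$ and $\Phi(y)$ agree on $S$.*

*Proof.* Say that $S$ *uses* row $e$ of $c^j$ if it contains an object $(j,e,\cdot)$. There is a class $j_0$ such that $S$ does not use row $e_{j_0}$ of $c^{j_0}$.

*Removing $\beta$.* If $j_0=\ell$, the second step of the deformation does not affect $S$, and we omit it.

Suppose that $j_0<\ell$. The change to $c^{j_0}$ does not affect $S$, so we undo it. The rows of $c^\ell$ used by $S$ are independent. Hence there is $\chi\in\mathbb R^V$ such that, for each of these rows $e$,
$$\sum_uc^\ell(e,u)\chi(u)=\begin{cases}1&\text{if }e=e_\ell,\\0&\text{otherwise.}\end{cases}$$
Instead of performing the second step, add $\beta\chi(v_\ell)\omega$ to $A^{j_0}(v)$ for every $v$.

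This leaves the objects of class $j_0$ unchanged, because the rows of $c^{j_0}$ sum to zero and $\chi(v_\ell)$ does not depend on $v_{j_0}$. The other classes below $\ell$ do not involve $A^{j_0}$. The objects of class $\ell$ in $S$ change exactly as in the second step.

In both cases, the structured objects of $S$ are now given by (5). The data are within $O(|\alpha|+|\beta|)$ of $y_0$, but some rows of the matrices $c^j$ with $j<\ell$ sum to $\alpha$.

*Removing $\alpha$.* For each $j<\ell$, the current rows of $c^j$ used by $S$ are independent when $\alpha$ is small, and their sums are $O(|\alpha|)$. Let $\kappa^j\in\mathbb R^V$ be the orthogonal projection of the all-ones vector onto the common kernel of these rows. Its entries are $1+O(|\alpha|)$. Make the following changes.

- For $j<\ell$, multiply each entry $c^j(e,u)$ of a used row by $\kappa^j(u)$. Reset the unused rows to their values in $y_0$.
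- Divide each $A^j(v)$ by $\prod_{i<\ell}\kappa^i(v_i)$.
- Multiply each $\sigma(j,e,v_{-j})$ by $\prod_{i<\ell,\,i\ne j}\kappa^i(v_i)$.

All rows now sum to zero, so the data form a valid parameter vector $y$. In (5), the new factors cancel for every structured object of $S$. The free objects have not changed. ∎

*Proof of Theorem 12.* For the linear problem, let $F$ map the configuration to the vectors $\lambda_iz_i$. For the affine problem, add the origin to these points. Both maps are separable.

The determinants that define degeneracy have degree at most $d\le\Delta$, and they do not vanish identically on the image of $F$. Before choosing $y_0$, add to $\mathcal T$ the local polynomials that Lemma 4 assigns to them.

There are finitely many pairs $(\mathbf e,S)$. So for small $\eta<\delta$, all the vectors $y$ of the Claim are within distance $\delta$ of $y_0$. Lemma 6 now gives condition 1 of Corollary 5.

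For small $t$, the input $F_t(z)$ is non-degenerate, by Lemma 4 applied to the added determinants. In $F_t(z^{\mathbf e})$, the group of $\mathbf e$ is linearly dependent, so it lies on a hyperplane together with the origin. This gives condition 2.

The required depth is therefore
$$\frac{|E|^\ell}{3(\Delta/\ell)^\ell}=\Omega(\nu^{\ell\gamma})=\Omega\bigl(n^{\ell\gamma/(\gamma+\ell-1)}\bigr).\qquad∎$$

**Corollary 13.** *For constants $d$ and $\Delta\ge d$, linear and affine degeneracy testing in $\mathbb R^d$ need depth*

1. *$\Omega(n^{1+1/(2\Delta+1)})$ if $d\ge4$;*
2. *$\Omega(n^{2-2/\lfloor d/2\rfloor})$ if $d\ge6$;*
3. *$\Omega(n^{\ell/2})$ if $d\ge\ell^\ell$ for an integer $\ell\ge2$.*

*Proof.* Apply Theorem 12 with $(\ell,h)$ equal to $(2,2)$, $(2,\lfloor d/2\rfloor)$ and $(\ell,\ell)$, respectively. In the last two cases use $\gamma>h-1$. ∎

## 8 Conclusion

We have shown that polynomial predicates can require far more tests than their number of sign patterns suggests. This determines the optimal depth of constant-degree trees for squared dynamic time warping in the plane, and for the Fréchet distances when the dimension is large compared with the degree. It also gives polynomial lower bounds for degeneracy testing in every fixed dimension from four on.

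The method has limits. It relies on the degree bound, so it gives no lower bound for algebraic computation trees or the real RAM. It does not settle the Fréchet distance when the degree is large compared with the dimension, the discrete Hausdorff distance, or affine degeneracy in dimensions two and three. It also remains open whether the exponent for degeneracy testing grows linearly with $d$, as it does for sidedness queries.

## References

1. N. Ailon, B. Chazelle. Lower bounds for linear degeneracy testing. *J. ACM* 52, 2005.
2. H. Alt, M. Godau. Computing the Fréchet distance between two polygonal curves. *Int. J. Comput. Geom. Appl.* 5, 1995.
3. L. Barba, J. Cardinal, J. Iacono, S. Langerman, A. Ooms, N. Solomon. Subquadratic algorithms for algebraic 3SUM. *Discrete Comput. Geom.* 61, 2019.
4. M. Ben-Or. Lower bounds for algebraic computation trees. *STOC*, 1983.
5. L. Blank. Fréchet distance in the imbalanced case. arXiv:2602.09551, 2026.
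6. K. Bringmann. Why walking the dog takes time: Fréchet distance has no strongly subquadratic algorithms unless SETH fails. *FOCS*, 2014.
7. K. Bringmann, M. Künnemann. Quadratic conditional lower bounds for string problems and dynamic time warping. *FOCS*, 2015.
8. F. Brüning, S.-W. Cheng, A. Driemel, H. Huang. Solving proximity problems for polygonal shapes via polynomials. arXiv:2308.05998.
9. K. Buchin, M. Buchin, C. Knauer, G. Rote, C. Wenk. How difficult is it to walk the dog? *EuroCG*, 2007.
10. K. Buchin, M. Buchin, W. Meulemans, W. Mulzer. Four Soviets walk the dog: improved bounds for computing the Fréchet distance. *Discrete Comput. Geom.* 58, 2017.
11. T. M. Chan, D. W. Zheng. Hopcroft's problem, log* shaving, 2D fractional cascading, and decision trees. *SODA*, 2022.
12. H. Edelsbrunner, J. O'Rourke, R. Seidel. Constructing arrangements of lines and hyperplanes with applications. *SIAM J. Comput.* 15, 1986.
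13. J. Erickson. New lower bounds for Hopcroft's problem. *Discrete Comput. Geom.* 16, 1996.
14. J. Erickson. Lower bounds for linear satisfiability problems. *Chicago J. Theoret. Comput. Sci.*, 1999.
15. J. Erickson, R. Seidel. Better lower bounds on detecting affine and spherical degeneracies. *Discrete Comput. Geom.* 13, 1995.
16. U. Feige, J. Kilian, M. Naor. A minimal model for secure computation. *STOC*, 1994.
17. D. Grigoriev. Topological complexity of the range searching. *J. Complexity* 16, 2000.
18. D. Grigoriev, M. Karpinski, F. Meyer auf der Heide, R. Smolensky. A lower bound for randomized algebraic decision trees. *STOC*, 1996.
19. A. Grønlund, S. Pettie. Threesomes, degenerates, and love triangles. *J. ACM* 65, 2018.
20. D. M. Kane, S. Lovett, S. Moran. Near-optimal linear decision trees for k-SUM and related problems. *J. ACM* 66, 2019.
21. F. Meyer auf der Heide. A polynomial linear search algorithm for the n-dimensional knapsack problem. *J. ACM* 31, 1984.
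22. R. Rado. A theorem on independence relations. *Quart. J. Math.* 13, 1942.
23. J. M. Steele, A. C. Yao. Lower bounds for algebraic decision trees. *J. Algorithms* 3, 1982.
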